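\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\e{\mathfrak{e}}
\def\Lb{{\underline{L}}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\K{\mathcal{K}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\W{\mathcal{W}}
\def\E{\mathcal{E}}
\def\les{\lesssim}
\def\ep{\varepsilon}

\begin{document}
\title[EMKG]{On global dynamics of the Einstein--Maxwell--Klein--Gordon equations in spherical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yang and Yu proved that large solutions of the massless Maxwell--Klein--Gordon equations on Minkowski spacetime disperse and peel. We couple these equations to gravity, in spherical symmetry, and allow data and charge of any size. We prove that a solution with complete null infinity obeys peeling estimates if and only if its mass ratio $2m/r$ stays away from $1$. Every other such solution approaches the exterior of a Reissner--Nordstr\"om black hole along a sequence of times, possibly after rescaling. For neutral or weakly charged fields, every globally regular solution peels, so blow-up in infinite time does not occur.
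\end{abstract}
\maketitle

A localized massless charged scalar field on Minkowski spacetime radiates away. A gravitating field may instead collapse to a black hole. Apart from naked singularities, one expects no third possibility. There should be no star-like state, however complicated its time dependence, and a solution which escapes collapse should decay as it does in flat spacetime. We study this form of the final state conjecture in spherical symmetry.

\bigskip

Let $\e\in\R$ be the coupling constant, $D=\nabla+i\e\mathbf{A}$ and $F=d\mathbf{A}$. The massless Einstein--Maxwell--Klein--Gordon equations are
\begin{equation}\label{EMKG}
\left\{\begin{aligned}
&R_{\mu\nu}=2\Re(D_\mu\phi\,\overline{D_\nu\phi})+2F_{\mu\alpha}F_\nu{}^\alpha-\tfrac12g_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta},\\
&\nabla^\nu F_{\mu\nu}=\e\,\Im(\phi\,\overline{D_\mu\phi}),\qquad D^\mu D_\mu\phi=0.
\end{aligned}\right.
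\end{equation}
For $\e=0$ and a regular center they reduce to the Einstein--scalar field equations.

\medskip

Without gravity, solutions exist globally by Eardley--Moncrief \cite{EM}. Yang--Yu \cite{YY} proved peeling for localized data of any size and charge, with no symmetry. Wei--Yang--Yu \cite{WYY} weakened the assumptions on the data.

With gravity, most is known for $\e=0$. Christodoulou proved decay for small data \cite{C86}, and showed that a positive final Bondi mass leads to a Schwarzschild exterior \cite{C87}. Dafermos--Rodnianski \cite{DR05} obtained decay rates outside the black hole. For large solutions without a black hole, the closest earlier work is that of Luk--Oh \cite{LO}. They proved sharp decay under a scale invariant scattering hypothesis, and deduced that a globally regular solution either decays or blows up at infinity in a scale invariant norm. They left open whether the second case occurs. Large dispersive solutions were constructed by Luk--Oh--Yang \cite{LOY}.

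For $\e\neq0$, Chae \cite{Chae} treated small data and Kommemi \cite{Ko} described the possible Penrose diagrams. Naked singularities exist \cite{C94,Zh} but are not generic \cite{C99,AT}. Decay on fixed Reissner--Nordstr\"om backgrounds was studied by Van de Moortel \cite{VdM} for weak charge, and by Gajic \cite{Ga} for the linear equation with large charge. We know of no earlier result on the dispersion of general large solutions of \eqref{EMKG}.

\section{Introduction to the main result}

We use Bondi coordinates $(u,r)$, in which $r$ is the area radius and the level sets of $u$ are the outgoing cones from the center:
\[
g=-ab\,du^2-2b\,du\,dr+r^2d\sigma_{\mathbf S^2},\qquad \mathbf A=A\,du,\qquad F=\frac{bQ}{r^2}\,du\wedge dr.
\]
The following conventions are in force.
\begin{itemize}
\item The Hawking mass $m$ and the mass ratio $\mu=2m/r$ are defined by $a=b(1-\mu)$.
\item $\Lb=\partial_u-\frac a2\partial_r$ and $D_\Lb=\Lb+i\e A$. A \emph{ray} is an integral curve of $\Lb$, that is, an ingoing light ray.
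\item $\psi=r\phi$, $u_+=1+u$ and $v_+=1+u+r$. Subscripts $u$ and $r$ denote partial derivatives.
\item Implicit constants may depend on the solution, unless they are called absolute.
\end{itemize}

A \emph{global solution} is a smooth solution on $\{0\le u<\infty,\ 0\le r<\infty\}$ with $a,b>0$, with $m=Q=0$ at $r=0$, with $b\to1$ and $A\to0$ as $r\to\infty$, and which is asymptotically flat in the sense that
\begin{equation}\label{AF}
\sup_{u\le T,\ r\ge0}\big((1+r)^2|\psi_r|+|\psi_{rr}|\big)<\infty\qquad\text{for each }T<\infty.
\end{equation}
No uniformity in $T$ is assumed. The coordinate $u$ is Bondi time, so its infinite range expresses the completeness of null infinity. If a black hole forms, the coordinates cover its exterior.

The Bondi mass $M(u)=m(u,\infty)$ is non-increasing, and we denote its limit by $M_f$. We call the solution \emph{globally regular} if the center has infinite proper time, that is, if $\int_0^\infty b(u,0)\,du=\infty$.

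\subsection{The main theorem}

\begin{theorem}[\bf Main result]\label{main}
Let $\e\in\R$. Every global solution of \eqref{EMKG} satisfies exactly one of the following.
\begin{itemize}
\item[(I)] \emph{Dispersion.} $M_f=0$, and for some constant $C$,
\begin{equation}\label{peeling}
\begin{gathered}
|\phi|\le Cu_+^{-1}v_+^{-1},\qquad|\partial_r(r\phi)|\le Cv_+^{-2},\qquad|D_\Lb(r\phi)|\le Cu_+^{-2},\\
r^{-2}|Q|\le Cu_+^{-2}v_+^{-2},\qquad M(u)\le Cu_+^{-3},\qquad|1-a|+|1-b|\le Cu_+^{-2}v_+^{-1}.
\end{gathered}
\end{equation}
\item[(II)] \emph{Black hole exterior.} $M_f>0$, and there is a set $\mathcal G\subset[0,\infty)$ of density one with the following property. Every sequence $u_n\to\infty$ in $\mathcal G$ has a subsequence along which
\[
(\phi,Q,m,b)(u_n+u,r)\longrightarrow\Big(0,\ Q_*,\ M_f-\frac{Q_*^2}{2r},\ 1\Big),\qquad|Q_*|\le M_f,
\]
locally uniformly in $u\in\R$ and $r>M_f+(M_f^2-Q_*^2)^{1/2}$. If $|Q_*|<M_f$ for one such limit, then the solution is not globally regular.
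\item[(III)] \emph{Extremal concentration.} $M_f=0$, $\e\ne0$, and there are $u_n\to\infty$ and $\lambda_n\to0$ such that
\[
\lambda_n^{-1}(|Q|,m)(u_n,\lambda_nr)\longrightarrow\Big(1,\ 1-\frac1{2r}\Big)
\]
locally uniformly in $r>1$. Moreover $\sup_r|\phi(u_n,r)|\ge c\,(|\e|\lambda_n)^{-1}$ for an absolute constant $c>0$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
A global solution obeys \eqref{peeling} if and only if $\sup_{u,r}2m/r<1$. It also obeys \eqref{peeling} in each of the following cases.
\begin{itemize}
\item[(a)] It is globally regular and $\limsup_{u\to\infty}\sup_r|Q|/r<1$.
\item[(b)] It is globally regular or has $M_f=0$, and its data satisfy $|\e|\big(M(0)+\sup_r|\psi(0,r)|\big)\le c_*$, where $c_*>0$ is an absolute constant.
\end{itemize}
\end{corollary}

\begin{remark}
The rates for $\phi$ and for the electric field $Q/r^2$ in \eqref{peeling} are those of \cite{YY}. In case (I) the whole mass and the whole charge are radiated. The theorem excludes stars and geons with arbitrary time dependence, as well as super-extremal limits along $\mathcal G$.
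\end{remark}

\begin{remark}
Condition (b) does not restrict the strength of gravity, and its smallness requirement is empty when $\e=0$. Thus every globally regular solution of the Einstein--scalar field equations in the class \eqref{AF} decays. This settles the alternative of Luk--Oh \cite{LO} in that class.
\end{remark}

\subsection{An outline of the proof: difficulties, ideas and novelties}

\subsubsection{The structure of the proof}
There are three steps.
\begin{itemize}
\item[Step 1] In the exterior region $r\ge R_0$ we take limits of time translates of the solution. We show that almost every limit, in the sense of long time averages, is static near infinity.
\item[Step 2] We propagate this information inward and identify the limit as a Reissner--Nordstr\"om exterior. We also show that a sub-extremal sphere which is almost trapped forces collapse. This gives (II).
\item[Step 3] Let $M_f=0$. If $\sup_r\mu$ does not tend to zero, we rescale and apply the previous steps again, which gives (III). Otherwise gravity is eventually weak, and we prove \eqref{peeling}.
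\end{itemize}

\subsubsection{Difficulties in the proof}
\begin{enumerate}
\item The conformal map which handles the interior in \cite{YY} is not available, and no Morawetz estimate is known where gravity is strong.
\item The electromagnetic interaction is scale invariant at large $r$ and is not small. A charged cloud at radius $R$ costs energy of order $1/R$ only. Such clouds may therefore appear at arbitrarily large scales, at rare times.
\item A scalar tail $\phi\sim c/r$ screens the charge. Perturbations of such a tail grow inward like a power of $1/r$ which can be arbitrarily large.
\item The condition $M_f=0$ says nothing about $\mu$ at scales $r\les M(u)$.
\end{enumerate}

\subsubsection{Key ideas and novelties of the proof}
\begin{enumerate}
\item The $r^2$-weighted energy identity of Dafermos--Rodnianski \cite{DR10}, also used in \cite{YY}, has a good sign for the full nonlinear system. We do not subtract the Coulomb field. The identity then gives no decay, but it gives a scale invariant bound on time average. Near spatial infinity, seen from a typical time, there are no clouds.
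\item The non-radiative linear modes are polynomials in time. A non-constant polynomial singles out the times near its roots, and a translation invariant measure cannot do so. This forces the screened charge to decay at the static rate, which overcomes the third difficulty.
\item Proposition \ref{collapse} gives a collapse criterion that involves a single sphere.
\end{enumerate}
The classification of non-radiative solutions as a route to asymptotics follows the philosophy of Duyckaerts--Kenig--Merle \cite{DKM}. Our blow-down arguments are modelled on the growth lemmas of Simon \cite{Si}. Proposition \ref{collapse} is inspired by the trapped surface criterion of Christodoulou \cite{C91} (see \cite{AT} for the charged case) and by the red-shift estimates of \cite{DR05}. The proofs below do not rely on these papers.

\subsection{Further discussions}
The theorem falls short of the full conjecture in two respects. First, for strong coupling we exclude neither (III) nor an extremal limit in (II) for a globally regular solution. Extremal black holes do form in this model, by Kehle--Unger \cite{KU}. Second, in (II) we obtain convergence only along a set of times of density one, with no rate, and we do not prove that $Q_*$ is unique.

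The constant in \eqref{peeling} comes from a compactness argument. One should not expect to bound it by the size of the data, since the data may be close to the threshold of collapse.

\section{Preparations}
\subsection{The null decompositions of equations}
We set
\[
h=\psi_r,\qquad\xi=D_\Lb\psi,\qquad\theta=r\phi_r=h-\phi,\qquad\zeta=rD_\Lb\phi=\xi+\tfrac a2\phi,\qquad S=\frac{i\e bQ}{2r^2}\psi.
\]
The spherically symmetric form of \eqref{EMKG} is
\begin{gather}
b_r=\frac br|\theta|^2,\qquad m_r=\frac{1-\mu}2|\theta|^2+\frac{Q^2}{2r^2},\qquad Q_r=\e\Im(\psi\bar h),\qquad A_r=-\frac{bQ}{r^2},\label{radial}\\
m_u=\frac1b\Big(\frac{a^2}4|\theta|^2-|\zeta|^2\Big),\label{mass}\\
D_\Lb h=\tfrac12a_r\theta+S,\qquad\xi_r=-\tfrac12a_r\phi-S,\qquad\Lb Q=-\e\Im(\psi\bar\xi).\label{wave}
\end{gather}
In the equations for $Q$ one may replace $(h,\xi)$ by $(\theta,\zeta)$. We have $m\ge0$ and $0<a\le b\le1$. Direct computation gives
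\begin{gather}
a_r=\frac br\Big(\mu-\frac{Q^2}{r^2}\Big),\qquad(ra)_r=b\Big(1-\frac{Q^2}{r^2}\Big),\qquad\Lb m=-\frac{|\zeta|^2}b-\frac{aQ^2}{4r^2},\label{ar}\\
D_\Lb\theta=\tfrac12a_r\theta-\frac\zeta r+S,\qquad\zeta_r=\frac{a\theta}{2r}-S,\qquad(r\theta)_r=rh_r,\label{theta}\\
\partial_r\Lb Q=\Lb Q_r-\tfrac12a_rQ_r=-\e\Im(h\bar\xi)-\frac{\e^2b|\psi|^2}{2r^2}Q.\label{Qwave}
\end{gather}
Differentiating the equation for $h$, we get
\[
D_\Lb h_r=a_rh_r+\tfrac12\Big(a_{rr}-\frac{a_r}r\Big)\theta+\frac{i\e bQ}{r^2}h+S_r.
\]
Hence, where $|\theta|$ and $|Q|/r$ are bounded, and with a constant depending only on these bounds,
\begin{equation}\label{hr}
\frac{|D_\Lb h_r|}b\les\Big(\mu+\frac{Q^2}{r^2}\Big)\frac{|h_r|}r+\Big(\mu+\frac{Q^2}{r^2}+|\theta|^2\Big)\frac{|\theta|}{r^2}+\frac{|\e Q|}{r^2}(|\phi|+|\theta|)+|\e\phi|^2|\theta|.
\end{equation}

The equations are invariant under reparametrizations of $u$, which multiply $a,b,A$ by a common factor, and under gauge transformations depending on $u$ only. They are also invariant under the scaling which divides $u,r,m,Q$ by $\lambda$ and multiplies $\e$ by $\lambda$.

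\subsection{Multiplier identities}
By \eqref{AF}, $\psi$ and $Q$ are bounded for bounded $u$. Hence $\zeta$ has a limit $\zeta_\infty(u)$ as $r\to\infty$. Then \eqref{mass} gives $M'=-|\zeta_\infty|^2$, so that $\zeta_\infty\in L^2(0,\infty)$. We may rewrite \eqref{mass} as
\begin{equation}\label{mass2}
\partial_u\Big(m+\frac{|\psi|^2}{2r}\Big)=\frac1b\Big(\frac{a^2}4|h|^2-|\xi|^2\Big)+\mu\,\Re\Big(\bar\phi\big(\xi+\tfrac a2h\big)\Big).
\end{equation}
Since $2\Re(S\bar h)=-\frac b{2r^2}(Q^2)_r$, multiplying the equation for $h$ by $2f(r)\bar h$ gives
\begin{equation}\label{rp}
\begin{split}
\frac d{du}\int_R^\infty f|h|^2dr&+\frac12\int_R^\infty\Big(af'|h|^2-b\Big(\frac f{r^2}\Big)'Q^2\Big)dr\\
&=\frac12\Big[f\Big(a|h|^2-\frac{bQ^2}{r^2}\Big)\Big]_R^\infty+\int_R^\infty f\Big(\frac{a_r}2|h|^2-a_r\Re(\phi\bar h)+\frac{bQ^2}{2r^3}|\theta|^2\Big)dr.
\end{split}
\end{equation}
For $0\le f\les1+r^2$ the boundary term at infinity is non-positive.

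\section{The analysis in the exterior region 0: uniform bounds and weighted estimates}

If $\mu(u,\cdot)\le\frac14$ on $[r,\infty)$, then \eqref{radial} and the Cauchy--Schwarz inequality give, with $M=M(u)$,
\begin{equation}\label{basic}
\int_r^\infty\Big(|\theta|^2+\frac{Q^2}{s^2}\Big)ds\le3M,\qquad\max\big(|\phi|^2,\ |\log b|,\ A^2\big)\le\frac{3M}r.
\end{equation}
If also $r\ge1$, we average $Q$ over $[r,r+r^{1/2}]$ and use $|Q_r|\le|\e\psi\theta|$ to get
\begin{equation}\label{Qbound}
|Q|\le C\big(M^{1/2}+|\e|M\big)r^{3/4}.
\end{equation}
We fix a large $R_0$ so that these bounds and $a\ge\frac9{10}$ hold in the \emph{exterior region} $r\ge R_0$. There $|a_r|+r^{-3}Q^2\le Cr^{-3/2}$, with $C$ independent of $R_0$.

\begin{lemma}\label{far}
In the exterior region, $|h|+|h_r|+|\zeta-\zeta_\infty|\les1$.
\end{lemma}
\begin{proof}
By \eqref{H1}, $\int_r^\infty|\phi|^2ds\les1$. Hence $\int_r^\infty|S|\,ds\les1$, and \eqref{theta} bounds $\zeta-\zeta_\infty$.

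Follow a ray backward to $u=0$. By \eqref{ar}, $\int(|\zeta|^2+r^{-2}Q^2)\,du\les1$ along it. Since $|\Lb|\phi||\le|\zeta|/r$, \eqref{H1} gives $\int|\phi|^2du\les1$, and so $\int|S|\,du\les1$. Gronwall's inequality in \eqref{wave} bounds $h$, and therefore $\theta$. The coefficient of $|h_r|$ and the remaining terms in \eqref{hr} are then integrable along the ray. This bounds $h_r$.
\end{proof}

Let $\E(u)=\int_{R_0}^\infty r|h|^2dr$, and let $\langle\cdot\rangle_T$ denote the average over $0\le u\le T$.

\begin{lemma}\label{averaged}
For $\Lambda\ge R_0$ and $0\le u_1<u_2$,
\begin{equation}\label{Qbox}
\frac1\Lambda\int_{u_1}^{u_2}\!\!\int_\Lambda^{2\Lambda}Q^2\,dr\,du\les u_2-u_1+\int_{R_0}^\infty r\min(r,\Lambda)|h(u_1,r)|^2dr.
\end{equation}
Uniformly in $T\ge1$ and $R\ge R_0$, we have
\begin{equation}\label{averages}
\langle\E\rangle_T\les1,\qquad\langle|\psi(\cdot,R)|^2\rangle_T\les\log R,\qquad\langle M-m(\cdot,R)\rangle_T\les\frac{\log R}R,\qquad\int_{R_0}^Rr\langle|\xi|^2\rangle_T\,dr\les1+\frac{R^2}T.
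\end{equation}
\end{lemma}
\begin{proof}
Use \eqref{rp} on $[R_0,\infty)$ with $f=r^2/(1+r/\Lambda)$, allowing $\Lambda=\infty$. Then $f'\ge f/r$ and $-(f/r^2)'=\Lambda^{-1}(1+r/\Lambda)^{-2}$. The boundary term at $R_0$ is bounded. The last integral is at most $C\int fr^{-3/2}(|h|^2+|\phi|^2)\,dr$. By \eqref{H2} with $\omega=f/r^2$, this is at most $C(R_0)+C\int fr^{-3/2}|h|^2dr$. For large $R_0$ the latter integral is absorbed on the left. This proves \eqref{Qbox}, and $\Lambda=\infty$ gives the bound for $\E$.

The second bound in \eqref{averages} follows from $|\psi(u,R)|^2\les1+\E(u)\log R$. The third follows from the equation for $m_r$, the first two bounds, and \eqref{Qbox} with $u_1=0$ summed over dyadic $\Lambda\ge R$. Finally, \eqref{mass2} gives $\langle|\xi|^2\rangle_T\les T^{-1}+\langle|h|^2+r^{-4}|\psi|^2\rangle_T$.
\end{proof}

\section{The analysis in the exterior region 1: rigidity of limiting fields}

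\subsection{Limits of time translates}
Write $\Phi=(\psi,h,Q,m,b,A)$ and $\K_K=\{r\ge R_0,\ |u|\le Kr\}$. We call $\K_K$, for $K\ge4$, a \emph{sector}.

\begin{definition}
A \emph{far field} is a continuous $\Phi$ on $\R\times[R_0,\infty)$ which solves \eqref{radial} and \eqref{wave}, such that $\psi,h,Q$ are locally Lipschitz, $\frac9{10}\le a\le b\le1$, and $(b,A)\to(1,0)$ as $r\to\infty$. It is \emph{non-radiative of mass $M$} if $m(u,\infty)=M$ for all $u$ and there is a constant $N$ such that, uniformly in each sector as $r\to\infty$,
\begin{equation}\label{nonrad}
|\psi|+|Q|=O(1),\qquad r(|h|+|\xi|)\to0,\qquad|\e\psi|\to N.
\end{equation}
We then define $\Delta\ge0$ by $\Delta(\Delta+1)=N^2$.
\end{definition}

For a point $P$, let $\X(P)$ be the set of points reached from $P$ by moving backward along rays and by increasing $r$ at fixed $u$. Since $a\ge\frac9{10}$, a region $\{|u|\le L+Kr\}$ with $K\ge3$ contains $\X(P)$ whenever it contains $P$.

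Consider the given solution, extended to $u<0$ independently of $u$. By Lemma \ref{far}, for bounded $r\ge R_0$ the derivatives of $\psi,h,Q,m$ are bounded by $C(1+|\zeta_\infty|^2)$. The functions $\log b$ and $A$ are integrals from infinity whose tails are uniformly small by \eqref{basic}. So the translates $\Phi_\tau=\Phi(\tau+\cdot,\cdot)$ are precompact for local uniform convergence.

Let $\Omega$ be the set of their limits as $\tau\to\infty$. Since $\zeta_\infty\in L^2$, each element of $\Omega$ is a far field. It obeys \eqref{basic}, \eqref{Qbound} and $|h|+|h_r|\les1$. Let $\P$ be any weak limit of the measures $T^{-1}\int_0^T\delta_{\Phi_\tau}d\tau$ as $T\to\infty$. It is a translation invariant probability measure on $\Omega$.

\begin{proposition}\label{typical}
$\P$-almost every $\Phi$ is non-radiative of mass $M_f$.
\end{proposition}
\begin{proof}
{\bf Step 1. Integral bounds.} We use \eqref{averages}, lower semicontinuity and translation invariance. Almost surely, $m(u,\infty)=M_f$ for almost every $u$, and for every $K$,
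\begin{equation}\label{L2}
\iint_{\K_K}\big(|h|^2+|\xi|^2+r^{-5/2}|\psi|^2\big)\,du\,dr<\infty.
\end{equation}
We also have, almost surely,
\begin{equation}\label{Qmax}
\sup_{\Lambda\ge R_0}\Lambda^{-2}\int_{|u|\le K\Lambda}\int_\Lambda^{2\Lambda}Q^2\,dr\,du<\infty.
\end{equation}
Indeed, average \eqref{Qbox} over $u_1\in[\tau-2K\Lambda,\tau-K\Lambda]$. This bounds the supremum for $\Phi_\tau$, over $\Lambda\le\tau/2K$, by $C_K(1+\E^*(\tau))$. Here $\E^*(\tau)=\sup_{\ell\le\tau}\ell^{-1}\int_{\tau-\ell}^\tau\E$. By the weak type maximal inequality, the supremum in \eqref{Qmax} exceeds $\lambda$ with probability at most $C_K/\lambda$. The rest of the proof is deterministic.

{\bf Step 2. The limit of $|\psi|$.} The function $|h|$ is uniformly Lipschitz, so \eqref{L2} gives $h\to0$ in sectors. By \eqref{wave},
\[
\partial_r\Lb|\psi|^2=2\Re(\bar h\xi)-r^{-1}a_r|\psi|^2,
\]
and the right side is integrable on sectors. For almost every $u$, $\Lb|\psi|^2=2\Re(\bar\psi\xi)$ tends to zero along a sequence $r\to\infty$, because $|\psi|^2\les r$ and $\xi(u,\cdot)\in L^2$. So the variation of $|\psi|^2$ along the backward ray from $P$ is bounded by the integral over $\X(P)$ of a fixed integrable function. This tends to zero as $P\to\infty$ in a sector.

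Two backward rays stay at a bounded distance, since $|a_r|\les r^{-3/2}$. As $h\to0$, $|\psi|$ has the same limit along both. Thus $|\psi|$ converges to a constant, uniformly in each sector.

{\bf Step 3. The charge is bounded.} Fix a sector, and let $\mathcal Q(R)$ be the supremum of $(R/r)^{4/5}|Q|$ over its part $r\ge R$. This is finite by \eqref{Qbound}. We integrate the equations \eqref{wave} for $h$ and $\xi$ from infinity, where both vanish, and obtain
\[
|Q_r|+|\Lb Q|\les|h|+|\xi|\les r^{-1}(1+\mathcal Q(r)).
\]
From $P=(u,r)$, move backward along the ray and then outward, each time by at most $\eta r$. The points reached fill an area comparable to $\eta^2r^2$. Averaging over them and using \eqref{Qmax}, we get $|Q(P)|\le C\eta^{-1}+C\eta\,\mathcal Q(r)$. Hence $\mathcal Q(R)\le C\eta^{-1}+C\eta\,\mathcal Q(R)$, and a small $\eta$ shows that $\mathcal Q$ is bounded.

{\bf Step 4. Conclusion.} Now $r(|h|+|\xi|+|A|)$ is bounded in sectors. In particular $m(u,\infty)=M_f$ for every $u$. The functions $(\psi,Q)(Ru,Rr)$ are locally equi-Lipschitz as $R\to\infty$. By \eqref{L2}, $R\,\xi(Ru,Rr)\to0$ in $L^2_{loc}$. The equation for $\xi_r$ then shows that $\e Q\psi=0$ in every limit. So $r^2S\to0$ in sectors. Integrating \eqref{wave} from infinity once more gives $r(|h|+|\xi|)\to0$.
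\end{proof}

\subsection{A blow-down lemma}
For $L\ge1$ let $\Y_L=\{|u|\le L+3r,\ r\ge1/L\}$. Given $\sigma<1$ and a function $Z$, we put
\[
Z_R(u,r)=Z(Ru,Rr),\qquad\|Z\|_R=\sup\big\{(R/r)^\sigma|Z(u,r)|:\ (u,r)\in\K_4,\ r\ge R\big\}.
\]

\begin{lemma}\label{blowdown}
Let $\Phi$ be a far field, and let $Z$ be locally Lipschitz with $\|Z\|_{R_0}<\infty$. Suppose that in each sector, at all points $P=(u,r)$ with $r$ large,
\begin{equation}\label{star}
r|\nabla Z(P)|\le C_K\sup_{(u',r')\in\X(P)}(r/r')^\sigma|Z(u',r')|.
\end{equation}
Then for each $L$ and all large $R$ we have $|Z_R|+r|\nabla Z_R|\le C_Lr^\sigma\|Z\|_R$ on $\Y_L$.
\end{lemma}
\begin{proof}
The dilate $R\Y_L$ lies in a fixed sector and contains $\X(P)$ for each of its points. Its part $r\ge LR$ lies in $\K_4$. Let $y(\rho)$ be the supremum of $r^{-\sigma}|Z_R|$ over $\Y_L\cap\{r\ge\rho\}$. Integrating \eqref{star} in $r$ gives $y(\rho)\le C_L\big(\|Z\|_R+\int_\rho^Ly\big)$ for $1/L\le\rho\le L$. Now apply Gronwall's inequality and then \eqref{star}.
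\end{proof}

A \emph{blow-down} of $Z$ is a locally uniform limit of $Z_R/\|Z\|_R$ on $\R\times(0,\infty)$, along a sequence $R\to\infty$.

\subsection{Decay of the screened charge}

\begin{proposition}\label{screen}
For $\P$-almost every $\Phi$, in each sector,
\begin{equation}\label{Qdecay}
|\nabla Q|\les r^{-\Delta-3/4}.
\end{equation}
\end{proposition}
\begin{proof}
By the ergodic decomposition we may assume that $N$ is deterministic. If $N=0$, the claim follows from \eqref{nonrad}. So let $N>0$. Choose $\sigma\in(0,\frac12)$ with $\Delta+\sigma\notin\mathbb Z$, and let $J=\lfloor\Delta+\sigma\rfloor$.

{\bf Step 1. The blow-downs of $Q$.} Writing $|\psi|^2h\bar\xi=(\bar\psi h)(\psi\bar\xi)$, we find
\[
|\e\Im(h\bar\xi)|\le|\psi|^{-1}\big(|h||\Lb Q|+|\xi||Q_r|\big)=o(r^{-1})|\nabla Q|.
\]
We integrate the two forms of \eqref{Qwave} from infinity and absorb the small terms. This gives \eqref{star} for $Z=Q$. If $\|Q\|_R=0$ for some $R$, the claim follows from Lemma \ref{blowdown}. Otherwise every blow-down of $Q$ solves \eqref{model} with $e=0$ and $\kappa=N^2$. By Lemma \ref{Liouville} it has the form $\sum_{j\le J}c_jp_j$, where $p_j$ is homogeneous of degree $j-\Delta<\sigma$.

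No blow-down vanishes. Indeed, the supremum defining $\|Q\|_R$ is attained at some radius $R'\ge R$, and it suffices to show that $R'/R$ stays bounded. If it did not, a blow-down at the scales $R'$ would be nonzero and bounded by $r^\sigma$ on all of $\{|u|\le4r\}$. This is impossible near $r=0$ for a sum of homogeneous functions of degrees less than $\sigma$.

{\bf Step 2. Good scales.} Choose a bounded linear map $\ell:C([-1,1]\times[1,2])\to\R^{J+1}$ with $\ell(\sum c_jp_j)=(c_j)$, and put $c(R)=\ell(Q_R)$. By Step 1, as $R\to\infty$,
\[
|c(R)|\approx\|Q\|_R,\qquad c_j(R/2)=2^{\Delta-j}c_j(R)+o(|c(R)|).
\]
Call $R$ \emph{good} if $\sum_{j\ge1}|c_j(R)|\le|c_0(R)|$. If $R$ is large and good, then $R/2$ is good and $|c_0(R/2)|\ge2^{\Delta-1/4}|c_0(R)|$. So if infinitely many $2^k$ are good, then all large ones are, and $\|Q\|_{2^k}\les2^{-k(\Delta-1/4)}$. By Lemma \ref{blowdown} this implies \eqref{Qdecay}.

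{\bf Step 3. Good scales are typical.} Let $E_k$ be the event that $2^k$ is not good. To a blow-down we attach the nonzero polynomial $\pi(u)=\sum c_ju^j$. The translate of the blow-down by $y$ has coefficients $\pi^{(j)}(y)/j!$. If $y$ is at distance more than $2J$ from the roots of $\pi$, then factoring $\pi$ gives
\[
\sum_{j\ge1}|\pi^{(j)}(y)|/j!\le\big(\exp(1/2)-1\big)|\pi(y)|<|\pi(y)|.
\]
Hence, for every $K$, almost surely
\[
\limsup_{k\to\infty}\big|\{y\in[0,K]:\ \Phi(2^ky+\cdot,\cdot)\in E_k\}\big|\le4J^2.
\]
Take expectations. Translation invariance and Fatou's lemma give $K\limsup\P(E_k)\le4J^2$. Since $K$ is arbitrary, $\P(E_k)\to0$. So almost surely infinitely many $2^k$ are good.
\end{proof}

\subsection{Non-radiative fields are static}

\begin{proposition}\label{static}
A non-radiative far field satisfying \eqref{Qdecay} is independent of $u$ on $\K_4\cap\{r\ge R\}$ for some $R$.
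\end{proposition}
\begin{proof}
{\bf Step 1. The derivative of $h$.} In each sector $|a_r|\les r^{-2}$ and $|a_{rr}|+|S_r|+|A_rh|\les r^{-3}$. Take the backward rays from $(u,r)$ and $(u,r+d)$. Their distance stays comparable to $d$. The difference $k$ of the values of $h$ on them tends to zero at infinity, and \eqref{wave} gives $|\frac d{du}|k||\les r^{-2}|k|+r^{-3}d$. Hence $|h_r|\les r^{-2}$.

{\bf Step 2. Differences in time.} Fix $s\in[0,1]$ and write $\delta f=f(\cdot+s,\cdot)-f$. Let $Z=(\delta\psi,\delta Q)$, so that $|Z|\les r^{-1}$ in sectors. Let $W$ and $H$ be the suprema of $|Z|$ and $r|\delta h|$ over $\X(P)$. We integrate \eqref{radial} from infinity, where $\delta m=0$, and find on $\X(P)$
\[
r|\delta m|+r^2(|\delta a|+|\delta b|)+r^3|\delta a_r|\les W+H,\qquad r|\delta A|+r^2|\delta S|\les W+r^{-2}H.
\]
With Step 1 this gives $|D_\Lb\delta h|+|\partial_r\delta\xi|\les r^{-2}W+r^{-3}H$. Integrating from infinity, we get $H\les W$ and $r|\delta\xi|\les W$ for large $r$. Since $\psi_u=\xi+\frac a2h-i\e A\psi$, it follows that $r|\nabla Z(P)|\les W$. So \eqref{star} holds for every $\sigma\le0$, uniformly in $s$.

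{\bf Step 3. The limiting equations.} By \eqref{nonrad} and \eqref{wave}, along a subsequence of any sequence $R\to\infty$, $(\psi_R,Q_R)$ converges to a constant $(\psi_0,Q_0)$ with $\e Q_0\psi_0=0$, and $RA_R\to Q_0/r$. Take differences in \eqref{Qwave} and \eqref{wave}. A blow-down $(w,q)$ of $Z$ then satisfies
\[
2q_{ur}-q_{rr}+\frac{N^2}{r^2}q=0,\qquad\Big(\partial_u-\frac12\partial_r+\frac{i\e Q_0}r\Big)w_r=\frac{i\e}{2r^2}(Q_0w+\psi_0q).
\]
By Lemma \ref{Liouville}, $q=0$ if $\sigma<-\Delta$. By the same lemma, $w=0$ if $q=0$ and $\sigma<0$.

{\bf Step 4. Vanishing of $Z$.} Let $z(r)=\sup_{|u|\le4r}|Z(u,r)|$, and suppose that $z$ does not vanish for all large $r$.

If $r^{\Delta+1/2}z(r)\to0$, take $\sigma=-\Delta-\frac12$, and let $R_n$ maximize $r^{-\sigma}z(r)$ over $r\ge n$. Then $\|Z\|_{R_n}=z(R_n)$, so a blow-down along $R_n$ is nonzero. This contradicts Step 3.

Otherwise $r_n^{\Delta+1/2}z(r_n)\ge c>0$ for some $r_n\to\infty$. Take $\sigma=-\frac12$, and let $R_n$ maximize $r^{1/2}z(r)$ over $r\ge r_n$. Then $\|Z\|_{R_n}=z(R_n)\ge cR_n^{-\Delta-1/2}$. A blow-down along $R_n$ is nonzero, and it has $q=0$ by \eqref{Qdecay}. This again contradicts Step 3.

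So $z$ vanishes for large $r$. By \eqref{star} and Gronwall's inequality, it vanishes beyond a radius independent of $s$. The other components of $\Phi$ are determined by \eqref{radial}.
\end{proof}

\section{The analysis in the interior region 0: black hole limits}

\subsection{Continuation of a static limit}
We allow the coupling constant to vary, for use in Section \ref{vanishing}.

\begin{proposition}\label{RN}
Let $\Phi_n$ be smooth solutions with coupling constants $\e_n\to\e$, with $a_n,b_n>0$ and $m_n\ge0$, defined for all $r>0$ on time intervals exhausting $\R$. Let $c_n\in\mathbb C$ satisfy $\e_nc_n\to0$. Suppose that $(\phi_n-c_n,\theta_n,Q_n,m_n,b_n,A_n)$ converges locally uniformly on $r\ge R_0$ to a non-radiative far field of mass $M$ which satisfies \eqref{Qdecay}. Then for some $|Q_*|\le M$,
\[
(\phi_n-c_n,Q_n,m_n,b_n)\longrightarrow\Big(0,\ Q_*,\ M-\frac{Q_*^2}{2r},\ 1\Big)
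\]
locally uniformly in $u\in\R$ and $r>M+(M^2-Q_*^2)^{1/2}$.
\end{proposition}
\begin{proof}
By Proposition \ref{static} the limit is static on $\K_4$ near infinity. The static equations form an analytic system of ordinary differential equations where $a>0$. Extend the static solution inward to its maximal interval $(r_*,\infty)$. Quantities without an index refer to this extension.

For a static solution $\zeta=i\e A\psi-\frac a2\theta$. The identity $Q_u=0$ then gives
\begin{equation}\label{staticQ}
aQ_r=-\e^2A|\psi|^2,\qquad\text{and hence}\qquad|\zeta|=\tfrac a2|\theta|,\qquad|\e A\psi|\le a|\theta|.
\end{equation}
The first identity, and so all three, hold on $(r_*,\infty)$ by analyticity.

{\bf Step 1. Convergence on $r>r_*$.} Fix $r_1>r_*$ and a large $R$. By \eqref{mass} and \eqref{staticQ}, $\int|\zeta_n|^2du\to\int|\zeta|^2du$ on $\{r=R,\ |u|\le4R\}$. Since $\zeta_n$ converges weakly there, it converges strongly in $L^2$.

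Let $\gamma_n$ be the ray of $\Phi_n$ from $(-4R,R)$, and set
\[
E_n(u)=\int_{\max(r_1,\gamma_n(u))}^R|\theta_n-\theta|^2dr,\qquad|u|\le4R.
\]
While $E_n\le1$, integrate $\phi_r=\theta/r$, \eqref{radial} and the equation for $\zeta_r$ inward from $R$. The differences between $(\phi_n-c_n,Q_n,m_n,b_n,A_n)$ and their static values are $O(E_n^{1/2})+o(1)$. The same holds for $a_n$ and, by \eqref{ar}, for $\partial_ra_n$. It holds for $\zeta_n$ up to the additional term $|\zeta_n-\zeta|(u,R)$.

The flux through the inner boundary is non-positive, so the transport equation \eqref{theta} yields
\[
E_n'\le CE_n+C|\zeta_n-\zeta|^2(u,R)+o(1),\qquad E_n(-4R)=0.
\]
Thus $E_n\to0$ uniformly. The static ray reaches $r_1$ at time $-2R+O(\log R)$. Letting $R\to\infty$, we obtain local uniform convergence on $\R\times(r_*,\infty)$. In particular $m\ge0$, so $a\le b\le1$, on $(r_*,\infty)$.

{\bf Step 2. Absence of hair.} By \eqref{radial} and \eqref{staticQ}, $(AQ)_r\le0$. Since $AQ\to0$, we get $AQ\ge0$, and then $(Q^2)_r\le0$. Let $p=|ra\theta|^2$. From \eqref{theta} and \eqref{staticQ},
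\[
p_r=2\e^2r|\psi|^2A\Big(2A-\frac{bQ}r\Big)\le\frac{4p}r.
\]
Suppose that $\theta(R)\ne0$ for some $R$. Then $p\ge cr^4$ on $(r_*,R]$.

Assume first that $r_*>0$, and put $y=ra$. Then $b_r\ge c'b/y^2$ and $y_r\le b$, so $b+c'/y$ is non-decreasing. Hence $a$ and $b$ are bounded below on $(r_*,R]$, and $\int|\theta|^2dr$ is finite. So $\phi,Q,A$ are bounded, and so is $\theta$ by its linear equation. This contradicts the maximality of the interval.

Assume now that $r_*=0$. If $Q\not\equiv0$, then $m_r\ge Q^2/2r^2\ge cr^{-2}$ near $0$. If $Q\equiv0$, then $A\equiv0$, $p$ is constant, and $m_r=p/(2r^2ab)\ge cr^{-2}$. In both cases $m$ becomes negative, a contradiction.

Hence $\theta\equiv0$, and $\phi\equiv0$ because $\psi$ is bounded. So $b=1$, $Q=Q_*$ and $m=M-Q_*^2/2r$. If $|Q_*|>M$, then $r_*=0$ and $m$ again becomes negative. Thus $|Q_*|\le M$, and $r_*$ is the horizon radius.
\end{proof}

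\subsection{A criterion for collapse}

\begin{proposition}\label{collapse}
For each $\varkappa\in(0,1)$ there is $c(\varkappa)>0$ with the following property. Suppose that at one point $(u_0,r_0)$ of a global solution
\[
1-\mu\le c(\varkappa),\qquad Q^2\le(1-\varkappa)r_0^2,\qquad|\e|r_0\le\varkappa^{-1},\qquad|\e\psi|\le c(\varkappa).
\]
Then $M_f\ge r_0/4$ and $\int_{u_0}^\infty b(u,0)\,du\le r_0$.
\end{proposition}
\begin{proof}
By scaling, $r_0=1$. In this proof constants depend only on $\varkappa$. We take $\delta$ small and $c(\varkappa)=\delta^4$.

{\bf Step 1. An inner ray.} On the cone $u=u_0$, let $r_1$ be the smallest number in $[1-\delta,1]$ with $b(r_1)\ge\delta^2b(1)$. Then $\int_{r_1}^1|\theta|^2dr\le2\log(1/\delta)$. Hence $|\e\phi|+|Q-Q(1)|\le\delta^{1/3}$ on $[r_1,1]$. By \eqref{ar}, $a(1)\ge\frac\varkappa2(1-r_1)\delta^2b(1)$. Since $a(1)\le\delta^4b(1)$, we must have $r_1>1-\delta$. So $b(r_1)=\delta^2b(1)$.

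Let $\gamma_1$ and $\gamma_2$ be the forward rays from $(u_0,r_1)$ and $(u_0,1)$. Indices $1,2$ will denote values on them. We make the bootstrap assumptions
\[
\gamma_2\ge1-\delta,\qquad a_2\le\delta b_2,\qquad b_1\le\delta b_2,
\]
and, between the rays, $|\e\phi|\le1$ and $Q^2\le(1-\frac\varkappa2)r^2$. Then $(ra)_r\ge\frac\varkappa2b$. In particular $\gamma_2^2-\gamma_1^2$ decreases, so $\gamma_1\ge1-3\delta$. Also, between the rays,
\[
\int_{\gamma_1}^rb\,ds\les a(r),\qquad\int_{\gamma_1}^ra|\theta|\,ds\le\Big(\int_{\gamma_1}^r(1-\mu)|\theta|^2ds\Big)^{1/2}\Big(\int_{\gamma_1}^rab\,ds\Big)^{1/2}\les a(r).
\]
By \eqref{theta} and \eqref{ar}, therefore,
\begin{equation}\label{zeta}
|\zeta|\le|\zeta_1|+Ca,\qquad\int\frac{|\zeta_1|^2}{b_1}\,du\le\frac12.
\end{equation}

{\bf Step 2. The red-shift.} Let $\mathcal R=\log(b_2/b_1)=\int_{\gamma_1}^{\gamma_2}r^{-1}|\theta|^2dr$. By \eqref{theta},
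\[
\mathcal R'\ge\int_{\gamma_1}^{\gamma_2}\frac{(ra)_r}{2r^2}|\theta|^2dr-C\int_{\gamma_1}^{\gamma_2}(|\zeta_1|+b)|\theta|\,dr.
\]
The first term is at least $\frac\varkappa4(b_2-b_1)$. For the second we use
\[
\int b|\theta|\,dr\les(a_2b_2)^{1/2}\le\delta^{1/2}b_2,\qquad|\zeta_1|\int|\theta|\,dr\le|\zeta_1|\mathcal R^{1/2}\le\frac{|\zeta_1|^2}{b_1}+\mathcal Re^{-\mathcal R}b_2.
\]
So $\mathcal R'\ge\frac\varkappa8b_2-C|\zeta_1|^2/b_1$. It follows that
\begin{equation}\label{redshift}
\frac{b_1}{b_2}\les\delta^2\exp\Big(-\frac\varkappa8\int_{u_0}^ub_2\Big),\qquad\int b_1\,du\les\delta^2,\qquad\int|\zeta_1|\,du\les\delta.
\end{equation}

{\bf Step 3. Closing the bootstrap.} We have $\int a_2\,du\le2\delta$. By \eqref{zeta} and \eqref{redshift}, $\int|\zeta|\,du\les\delta$ along each ray between $\gamma_1$ and $\gamma_2$. So $|\phi|$ and $Q$ change by $O(\delta)$ along it. Next, $y=\gamma_2-2m_2>0$ satisfies
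\[
y'=-\frac{a_2}2\Big(1-\frac{Q_2^2}{\gamma_2^2}\Big)+\frac{2|\zeta_2|^2}{b_2}\le-\frac\varkappa8a_2+C\delta^2\frac{|\zeta_1|^2}{b_1}.
\]
Hence $y+\frac\varkappa4(1-\gamma_2)\les\delta^2$. All the bootstrap assumptions are improved, so they hold for all $u\ge u_0$. Thus $m_2\ge\frac14$ for all time. Since $b(u,0)\le b_1$, \eqref{redshift} bounds the proper time of the center.
\end{proof}

\begin{lemma}\label{noextremal}
There are absolute constants $c_0,c_1>0$ with the following property. Suppose that the solution is globally regular or that $M_f=0$. If $|\e|r(1+|\phi|)\le c_0$ for $r\le R$ on a cone $u=\mathrm{const}$, then $|Q|\le r/2$ and $1-\mu\ge c_1$ there.
\end{lemma}
\begin{proof}
Let $c_1=c(\frac12)$. Near the center $Q=O(r^2)$. As long as $Q^2\le r^2/2$, Proposition \ref{collapse} gives $1-\mu\ge c_1$. Hence $\int_0^r|\theta|^2\le r/c_1$, and $|Q|\le c_0\int_0^r|\theta|\le c_0c_1^{-1/2}r\le r/2$ for small $c_0$. Continuity in $r$ finishes the proof.
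\end{proof}

\subsection{The case $M_f>0$}
Let $\mathcal B$ be the compact set of Reissner--Nordstr\"om far fields with mass $M_f$ and $|Q_*|\le M_f$. By Propositions \ref{typical}, \ref{screen} and \ref{RN}, every limit measure $\P$ is supported on $\mathcal B$. So the average of $\mathrm{dist}(\Phi_\tau,\mathcal B)$ over $[0,T]$ tends to zero. Hence this distance tends to zero along a set $\mathcal G$ of density one.

Proposition \ref{RN} with $c_n=0$ now gives the convergence stated in (II). If $|Q_*|<M_f$, then for large $n$ Proposition \ref{collapse} applies at a fixed radius slightly larger than the horizon radius. This proves (II).

\section{The analysis in the interior region 1: vanishing final mass}\label{vanishing}

In this section $M_f=0$, except in the final proof of Corollary \ref{cor}.

\subsection{Regions of small mass ratio}
Fix $r_0>0$. By \eqref{basic} and the argument for \eqref{Qbound}, the functions $\mu$, $\phi$, $1-b$ and $r^{-3/4}Q$ tend to zero uniformly on $r\ge r_0$ as $u\to\infty$. Integrating \eqref{wave} and \eqref{hr} along rays from $R_0$ to $r_0$ bounds $h$ and $h_r$ there for large $u$. Since $\int_{r_0}^\infty|\theta|^2\to0$, it follows that $\theta\to0$ uniformly on $r\ge r_0$. Using \eqref{hr} again, we obtain
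\begin{equation}\label{C1}
\limsup_{u\to\infty}\sup_{r\ge r_0}|h_r|\le C_1,\qquad\text{with $C_1$ independent of $r_0$}.
\end{equation}

Let $\ep>0$ be smaller than a suitable absolute constant. If $\mu(u,\cdot)\le\ep$ on $[r,\infty)$, then \eqref{radial} gives
\begin{equation}\label{dyadic}
\int_r^{2r}\Big(|\theta|^2+\frac{Q^2}{s^2}\Big)ds\le3\ep r,\qquad\text{and hence}\qquad a\ge\tfrac12r^{1/2}\quad\text{if $r\le1$ and $u$ is large}.
\end{equation}

\begin{lemma}\label{weak}
There are $r_0\in(0,\frac12)$ and $U$, depending on $\ep$, with the following property. Let $\W$ be a closed set on which $\mu\le\ep$, and which is invariant under increasing $r$. Suppose that $\W\cap\{r\le1\}$ is compact, lies in $\{u\ge U\}$, and contains the backward ray from each of its points up to $r=1$. Then on $\W\cap\{r\le r_0\}$,
\[
r|h_r|+|\theta|+r^{-1}|Q|\le C\ep^{1/2}.
\]
Moreover, along a ray in $\W$ parametrized by $r$, the quantity $X=r|h_r|$ satisfies
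\begin{equation}\label{X}
X(r)\le\Big(\frac r{r'}\Big)^{9/10}X(r')+C\int_r^{r'}\Big(\frac rs\Big)^{9/10}\big(\ep|\theta|+(\ep s)^{1/2}\big)\frac{ds}s,\qquad r\le r'\le r_0.
\end{equation}
The constants $C$ are absolute.
\end{lemma}
\begin{proof}
Choose $r_0$ small and then $U$ large. By \eqref{C1} we may assume that $X\le\frac14\ep^{1/2}$ for $r_0\le r\le2r_0$. By \eqref{basic} we may assume that $|\e|(1+|\phi|)\le r^{-1/2}$ on $\W\cap\{r\le2r_0\}$. Then \eqref{dyadic} and $|Q_r|\le|\theta|$ give $|Q|\le C\ep^{1/2}r$.

Suppose that $X\ge\ep^{1/2}$ somewhere in $\W\cap\{r\le r_0\}$, and take such a point with the largest $r$. At larger radii up to $r_0$, \eqref{dyadic} and $(r\theta)_r=rh_r$ give $|\theta|\le C\ep^{1/2}$. Along the backward ray, \eqref{hr} then gives
\[
\Big|\frac d{dr}|h_r|\Big|\le C\ep\Big(\frac{|h_r|}r+\frac{|\theta|}{r^2}\Big)+C\ep^{1/2}r^{-3/2},
\]
which implies \eqref{X}. At the chosen point this yields $X\le(\frac14+C\ep+Cr_0^{1/2})\ep^{1/2}$, a contradiction. So $X<\ep^{1/2}$ throughout, and the same reasoning gives the other claims.
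\end{proof}

\subsection{Concentration}

\begin{proposition}\label{concentration}
If $\limsup_{u\to\infty}\sup_r\mu>0$, then {\rm(III)} holds.
\end{proposition}
\begin{proof}
{\bf Step 1. Choice of scales.} Fix a small $\ep$ below this upper limit. Let $\varrho(u)$ be the largest $r$ with $\mu(u,r)\ge\ep$, or $0$ if there is none. This function is upper semicontinuous and tends to zero. Choose $T_n\ge n^2$ with $\varrho(T_n)>0$, and let $u_n$ maximize $\varrho(u)^{1/2}+u/n$ on $[0,T_n]$. Then $u_n\ge n^2-Cn$ and $\varrho_n=\varrho(u_n)>0$. Moreover $\mu\le\ep$ on
\[
\W_n=\big\{0\le u\le u_n,\ r^{1/2}\ge\varrho_n^{1/2}+(u_n-u)/n\big\}.
\]
By \eqref{dyadic}, $r^{1/2}$ grows at rate at least $\frac18$ along backward rays in $\W_n\cap\{r\le1\}$. So Lemma \ref{weak} applies to $\W_n$ for large $n$.

Rescale by $\varrho_n$ and move $u_n$ to $0$. Choose the time parameter and the gauge so that $b_n=1$ and $A_n=0$ on $r=2$. By \eqref{dyadic}, the rescaled $\W_n$ contains $[-cn,0]\times[2,\infty)$. We have $\e_n=\varrho_n\e\to0$, and $|\e_n\phi_n|\les\varrho_n^{1/2}$ there by \eqref{basic}.

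{\bf Step 2. Decay in $r$.} For $r\ge2$ let $\Theta(r)=\sup_L\limsup_n\sup_{-L\le u\le0}|\theta_n(u,r)|$. Define $\bar X$ in the same way from $r|\partial_rh_n|$. Both are bounded. By \eqref{X}, $(r\theta)_r=rh_r$ and Fatou's lemma,
\[
\bar X(r)\le C\ep\int_r^\infty\Big(\frac rs\Big)^{9/10}\Theta(s)\frac{ds}s,\qquad\Theta(r)\le\frac Cr+\frac1r\int_2^r\bar X\,ds.
\]
The composition of the two integral operators has norm $O(\ep)$ both on $L^\infty$ and on $r^{-3/4}L^\infty$. Iterating, we obtain
\begin{equation}\label{Theta}
\Theta(r)+\bar X(r)\les r^{-3/4}.
\end{equation}
Since $\partial_rQ_n\to0$, it follows from \eqref{radial} that the upper limits of $|Q_n|$, $m_n$ and $b_n$ are bounded independently of $r$.

{\bf Step 3. A window without radiation.} By \eqref{mass}, $\partial_um_n(u,R)\le CR^{-3/2}+o(1)$ for bounded $u\le0$. By Helly's theorem we may assume that $m_n(\cdot,R)$ converges pointwise on $(-\infty,0]$ for each integer $R\ge2$. These limits increase with $R$ and lie within $CR^{-1/2}$ of their supremum $\mathcal M(u)$. So $\mathcal M$ is bounded and non-increasing, and $\mathcal M(0)\ge\ep/2$. Put $M=\mathcal M(-\infty)>0$.

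Now move the origin of time to $-L_n$, where $L_n\to\infty$ sufficiently slowly. The proof of \eqref{Theta} then applies on every compact interval $I\subset\R$. By \eqref{mass},
\[
\limsup_n\Big(\sup_I|m_n(\cdot,R)-M|+\int_I|\zeta_n(u,R)|^2du\Big)\le C_IR^{-1/2}.
\]
By \eqref{theta}, $|\zeta_n(u,r)-\zeta_n(u,R)|\le Cr^{-3/4}+o(1)$ for $2\le r\le R$. So $\zeta_n$ is bounded up to an error that tends to zero in $L^2(I)$. By \eqref{wave}, the $h_n$ are locally equi-Lipschitz.

With $c_n=h_n(0,2)$, a subsequence of $(\phi_n-c_n,\theta_n,Q_n,m_n,b_n,A_n)$ therefore converges locally uniformly on $\R\times[2,\infty)$. The limit solves \eqref{radial} and \eqref{wave} with coupling constant zero. It has constant charge, $m(u,\infty)=M$, and $|\theta|+|\zeta|+r|h_r|\les r^{-3/4}$. After a further change of time parameter and gauge, $(b,A)\to(1,0)$ at infinity. The gauge change is harmless because $\e_n\phi_n\to0$.

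By \eqref{wave}, the limit of $h$ as $r\to\infty$ does not depend on $u$. We absorb it into $c_n$. Integrating \eqref{wave} from infinity gives $|h|\les r^{-7/4}$. So $\psi$ is bounded and $|\xi|\les r^{-2}$. The limit is thus non-radiative with $N=0$, and \eqref{Qdecay} is trivial.

{\bf Step 4. The limit is extremal.} By Proposition \ref{RN}, the sequence converges to a Reissner--Nordstr\"om exterior with $|Q_*|\le M$. If $|Q_*|<M$, Proposition \ref{collapse} applies for large $n$ and gives $M_f>0$. So $|Q_*|=M$. This is the convergence in (III), with $\lambda_n=M\varrho_n$ and with $u_n$ replaced by the new origin of time.

At $r=\frac32\lambda_n$ we have $|Q|/r\to\frac23$. So the hypothesis of Lemma \ref{noextremal} must fail with $R=\frac32\lambda_n$. This gives $\e\ne0$ and the lower bound for $\phi$.
\end{proof}

\subsection{The peeling estimates}

\begin{proposition}\label{decay}
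If $\sup_r\mu(u,r)\to0$ as $u\to\infty$, then \eqref{peeling} holds.
\end{proposition}
\begin{proof}
{\bf Step 1. The metric becomes flat.} For every small $\ep$, large $U$ and any $T$, Lemma \ref{weak} applies to $\W=\{U\le u\le T,\ u+8r^{1/2}\ge U+8\}$. Hence $\sup_r(|\theta|+r^{-1}|Q|)\to0$.

Fix one such $\ep$. Let $Y$ be the supremum of $r^{-1/2}X$ over $U+8\le u\le T$, $r\le r_0$. Then $|\theta|\le Yr^{1/2}$ there, because $(r\theta)_r=rh_r$. So \eqref{X} gives $Y\le C'+C\ep Y$, with $C'$ independent of $T$. Thus
\begin{equation}\label{Holder}
|\theta|\les r^{1/2},\qquad|\phi|\les1,\qquad|Q|+m\les r^2\qquad\text{for }r\le1,
\end{equation}
uniformly in $u$. By dominated convergence and \eqref{basic}, $\int_0^\infty r^{-1}|\theta|^2dr\to0$. So $a,b\to1$ uniformly in $r$. By \eqref{Qbound}, we also have $\sup_r(1+r^{1/2})(\mu+r^{-2}Q^2)\to0$.

{\bf Step 2. Weighted energies.} Let $E_p=\int_0^\infty r^p|h|^2dr$. Since $E_0=\int|\theta|^2dr$, we have $M\approx E_0+\int r^{-2}Q^2dr$ for large $u$. Use \eqref{rp} with $R=0$, first for $f=r$ and then for $f=r^2$. By Step 1 and \eqref{H2}, the last integral is $o(1)E_0$ in the first case and $o(1)E_{1/2}$ in the second. As $E_{1/2}\le E_0+E_1$, for large $u$ we get
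\[
E_1'+cM\le0,\qquad(E_1+E_2)'+cE_1\le0.
\]
Both $M$ and $E_1$ are non-increasing, so $E_2\les1$, $E_1\les u^{-1}$ and $M\les u^{-2}$.

Write $v=u+r$. By the Cauchy--Schwarz inequality, $(\int_0^r|h|)^2\les\min(ru^{-2},u^{-1})$. Moreover $|Q|\le|\e|(\int_0^r|h|)^2$. With \eqref{Holder} this yields
\begin{equation}\label{coeff}
r^{-1}|Q|\les u^{-1}v^{-1},\qquad|a_r|\les\min(1,u^{-2}r^{-2}).
\end{equation}

{\bf Step 3. Pointwise decay.} Take $U$ large, and let $Y$ now be the supremum of $v^2|h|$ over $U\le u\le T$. It is finite by \eqref{AF}. Then $|\phi|+|\theta|\les Yu^{-1}v^{-1}$. Along a ray, $v$ changes only by a bounded factor. We split the ray at $r=u$ and use \eqref{coeff} to find
\[
\int\big(|a_r||\theta|+|S|\big)\,du\les U^{-1}Yv^{-2}.
\]
So \eqref{wave} gives $Y\le C_U+CU^{-1}Y$. For large $U$ this bounds $Y$ independently of $T$.

The estimates for $h$, $\phi$, $Q$ and $M$ in \eqref{peeling} follow. The estimate for $\xi$ follows from $\xi(u,0)=-\frac a2\phi(u,0)$, \eqref{wave} and \eqref{coeff}. Finally, \eqref{radial} and \eqref{Holder} give $\mu\les u_+^{-3}v_+^{-1}$ and $1-b\les u_+^{-2}v_+^{-2}\log(1+u_+)$.
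\end{proof}

The alternatives (I)--(III) exclude each other, so Theorem \ref{main} is proved.

\begin{proof}[Proof of Corollary \ref{cor}]
In case (I) we have $\sup\mu<1$. In cases (II) and (III) we have $\sup\mu=1$. This proves the equivalence.

Suppose that the solution is globally regular or has $M_f=0$, and that (I) fails. Then the limit in (II) or (III) is extremal. So $|Q|/r\to1$ along a sequence of points with $u\to\infty$ and $r\le R:=8M(0)$. This proves (a).

Under (b), the hypothesis of Lemma \ref{noextremal} holds on $r\le R$ at $u=0$. While it holds, the lemma gives $\int_0^r|\theta|^2\le r/c_1$. By \eqref{basic}, $|\phi(u,R)|\le1$. Hence $|\phi|\le C(1+\log(R/r))$ with $C$ absolute, and $|\e|r(1+|\phi|)\le Cc_*\le c_0/2$. By continuity the hypothesis holds for all $u$. So $|Q|\le r/2$ on $r\le R$ for all time, which excludes an extremal limit.
\end{proof}

\appendix
\section{Tool kit}

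\subsection{Hardy inequalities}
Integration by parts gives
\begin{equation}\label{H1}
\int_{r_1}^{r_2}|f|^2dr\le2r_2|f(r_2)|^2+4\int_{r_1}^{r_2}r^2|f'|^2dr.
\end{equation}
It also gives, for $0\le p<1$ and non-increasing $\omega\ge0$,
\begin{equation}\label{H2}
\int_R^\infty\omega r^{p-2}|f|^2dr\le C_p\Big(\omega(R)R^{p-1}|f(R)|^2+\int_R^\infty\omega r^p|f'|^2dr\Big).
\end{equation}
The boundary term is absent if $R=0$ and $f(0)=0$.

\subsection{A Liouville theorem}

\begin{lemma}\label{Liouville}
Let $e\in\R$, $\kappa\ge0$ and $\sigma<1$. Let $z$ be a locally Lipschitz solution on $\R\times(0,\infty)$ of
\begin{equation}\label{model}
2z_{ur}-z_{rr}+\frac{2ie}rz_r+\frac{\kappa-ie}{r^2}z=0,
\end{equation}
with $|z|+r|\nabla z|\le C_Lr^\sigma$ on each $\Y_L$.
\begin{itemize}
\item[(i)] If $\kappa=0$ and $\sigma<0$, then $z=0$.
\item[(ii)] If $e=0$ and $\kappa=\Delta(\Delta+1)$ with $\Delta>0$, then $z=\sum_{0\le j\le\Delta+\sigma}c_jp_j$. Here $p_j$ is the solution which is homogeneous of degree $j-\Delta$ and is a polynomial in $u$ with leading term $u^jr^{-\Delta}$. Moreover $\partial_up_j=jp_{j-1}$.
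\end{itemize}
\end{lemma}
\begin{proof}
With $D_0=\partial_u-\frac12\partial_r+\frac{ie}r$, the equation can be written in the two forms
\[
D_0z_r=\frac{ie-\kappa}{2r^2}z,\qquad\partial_rD_0z=-\frac{ie+\kappa}{2r^2}z.
\]
Both $z_r$ and $D_0z$ vanish at infinity in $\Y_L$. If $|z|\le Br^{-\lambda}$ on $\Y_L$ with $\lambda>-1$, integration from infinity gives
\begin{equation}\label{gain}
|z_r|+|D_0z|\le\frac{2(|e|+\kappa)}{1+\lambda}Br^{-\lambda-1}\qquad\text{on }\Y_L.
\end{equation}
We apply this to difference quotients in $u$. By induction, $\partial_u^jz$ satisfies the hypotheses with $\sigma-j$ in place of $\sigma$. For large $\lambda=j-\sigma$, integrating \eqref{gain} in $r$ improves $B$ to $B/2$. Hence $\partial_u^jz=0$ for large $j$.

So $z$ is a polynomial in $u$. If its degree is $j$, its leading coefficient is a static solution which is $O(r^{\sigma-j})$ at infinity. The static equation is of Euler type, with exponents $\frac12+ie\pm(\frac14+\kappa-e^2)^{1/2}$. For $\kappa=0$ both have non-negative real part, which proves (i).

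In case (ii) the exponents are $-\Delta$ and $\Delta+1$. So the leading coefficient is a multiple of $r^{-\Delta}$, and $j\le\Delta+\sigma$. The coefficients of $p_j=\sum_{k\le j}\alpha_ku^{j-k}r^{k-\Delta}$ are determined recursively from $\alpha_0=1$, because $-\Delta<k-\Delta<\Delta+1$ for $1\le k\le j$. Uniqueness gives $\partial_up_j=jp_{j-1}$. We subtract a multiple of $p_j$ from $z$ and conclude by induction on the degree.
\end{proof}

\end{document}
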